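# The de Almeida–Thouless transition in long-range spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ising spin glass on $\mathbb Z^d$ with independent Gaussian couplings of variance $|x-y|^{-\alpha d}$, where $d\ge1$ and $1<\alpha<2$. We show that replica symmetry is broken at low temperature in every uniform magnetic field. For a Gaussian random field, we show that the largest field strength at which it is broken is $T^{-(2/\alpha-1)+o(1)}$ as the temperature $T$ tends to zero. This answers two questions of Franz, Parisi and Ricci-Tersenghi. Both lower bounds come from one criterion, valid in an arbitrary field.

## 1 Introduction and main results

In mean-field theory the spin glass phase survives in a magnetic field, up to the line found by de Almeida and Thouless [1]. In the droplet theory of finite-dimensional systems, any field destroys it [7]. The power-law model of Kotliar, Anderson and Stein [12] is a standard setting in which to compare these predictions.

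Order in zero field was proved recently by Franz [8] for $d=1$ and, as reported there, by Okuyama and Ohzeki for all $d$. Extending [8], Franz, Parisi and Ricci-Tersenghi [9] proved replica symmetry breaking for $d=1$ and all $1<\alpha<2$, in zero field and in a centred Gaussian field. They bounded the critical field above by $C/T$ and below by an unspecified power of $1/T$, with an explicit power when $\alpha<4/3$. They ask whether the Gaussian field can be replaced by a uniform one, and what the true growth law of the critical field is. Their proof uses Pei's theorem that the free energy is concave in the variances (see [8, Lemma 6]). That theorem is proved by a gauge symmetry which a uniform field destroys.

In this paper we answer both questions, in every dimension.

Fix $d\ge1$ and $1<\alpha<2$. Let $\Lambda=\{1,\dots,L\}^d$, and let $|x-y|$ be the sup-norm distance, either in the box or on the torus. The couplings $J_{xy}$ are independent centred Gaussians with variance $|x-y|^{-\alpha d}$. The field $(h_x)$ is deterministic, or random and independent of the couplings. At temperature $T=1/\beta$ the Gibbs measure on $\{-1,1\}^\Lambda$ is
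$$
\mu(\sigma)=\frac1Z\exp\Big(\beta\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+\beta\sum_xh_x\sigma_x\Big).
$$
The *replicas* $\sigma^1,\sigma^2,\dots$ are independent samples from $\mu$. We write $\langle\cdot\rangle$ for the average over replicas and $\mathbb E$ for the average over all randomness. Put
$$
R_B=\frac1{|B|}\sum_{x\in B}\sigma^1_x\sigma^2_x,\qquad V_L=\mathbb E\big[\langle R_\Lambda^2\rangle-\langle|R_\Lambda|\rangle^2\big].
$$
We say that *replica symmetry is broken* if $\liminf_{L\to\infty}V_L>0$. Throughout, $\gamma=2/\alpha-1$, and constants may depend on $d$ and $\alpha$.

**Theorem 1** (transition in a uniform field). *There are $c,T_0,T_1>0$ such that the following hold for deterministic fields, and in particular for constant ones.*

*(a) If $T\le T_0$ and $|h_x|\le c\sqrt{\log(1/T)}$ for all $x$, then replica symmetry is broken.*

*(b) If $T\ge T_1$, then $V_L\to0$.*

**Theorem 2** (growth of the critical field). *Let the $h_x$ be independent centred Gaussians with standard deviation $H$.*

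*(a) For every $\varepsilon>0$ there is $T_0>0$ such that replica symmetry is broken whenever $T\le T_0$ and $0\le H\le T^{-\gamma+\varepsilon}$.*

*(b) There is $C$ such that $V_L\to0$ whenever $T\le1$ and $H\ge CT^{-\gamma}$.*

Parts (a) follow from a criterion which assumes nothing about the law of the field.

**Theorem 3** (instability of replica symmetry). *For every $\varepsilon>0$ there is $T_0>0$, not depending on the field, with the following property. Suppose that $T\le T_0$ and that, for all large $L$ and all nearest neighbours $x,y$,*
$$
\mathbb E\big[1-\langle\sigma_x\sigma_y\rangle^2\big]\ge T^{2/\alpha-\varepsilon}. \tag{1}
$$
*Then replica symmetry is broken.*

A spin has about $T^{-2/\alpha}$ couplings larger than $T$, so this is the threshold that the heuristic of Efros and Shklovskii [5] would predict. Theorem 2(b) shows that the exponent $2/\alpha$ cannot be increased.

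The proof of Theorem 3 uses one further result. Let $\Lambda^*=\{1,\dots,2^n\}^d$ with $L/2<2^n\le L$. An *$N$-box* is a dyadic subcube of $\Lambda^*$ with $N$ sites. A *random $N$-box* is chosen uniformly and independently of everything else. We write $\mathbb E_k$ and $\operatorname{Var}_k$ for expectation and variance given the field, any random boxes, and $\sigma^1,\dots,\sigma^k$. The couplings are not conditioned on.

**Theorem 4** (polynomial rate of concentration). *Let the field and the temperature be arbitrary, and let $B$ be a random $N$-box. If $\liminf_LV_L=0$, then*
$$
\liminf_{L\to\infty}\ \mathbb E\big|R_B^2-\mathbb E_1R_B^2\big|\le C(\beta^2N^{2-\alpha})^{-1/64}.
$$

Section 2 derives Theorems 1 and 2 from Theorem 3, and Section 3 collects some Gaussian estimates. Theorems 4 and 3 are then proved in that order. The last section lists what remains open.

## 2 Proof of Theorems 1 and 2

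Let $S=\sup_{L,x}\sum_y\mathbb EJ_{xy}^2$, which is finite.

*Proof of 1(a).* Let $x,y$ be neighbours. Summing over the other spins, the law of $(\sigma_x,\sigma_y)$ is proportional to
$$
\exp\beta\big[(h_x+A_1)\sigma_x+(h_y+A_2)\sigma_y+(J_{xy}+A_3)\sigma_x\sigma_y\big],
$$
where the $A_i$ do not depend on $h_x,h_y,J_{xy}$. The variables $A_1,A_3$ are odd functions of the vector of remaining couplings at $x$, and are $1$-Lipschitz in each coordinate. The same holds for $A_2$ at $y$. The Gaussian Poincaré inequality gives $\mathbb EA_i^2\le S$.

It follows that $1-\langle\sigma_x\sigma_y\rangle^2=\cosh^{-2}\beta(J_{xy}+U)$, where $U$ is independent of $J_{xy}$ and $|U|\le|h_x|+|h_y|+\sum_i|A_i|$. For $T\le1$, the event $|J_{xy}+U|\le T$ shows that the left side of (1) is at least
$$
c'T\exp\big(-C(h_x^2+h_y^2)\big). \tag{2}
$$
For small $c$ and $T$ this exceeds $T^{1+\gamma/2}$. Theorem 3 applies with $\varepsilon=\gamma/2$. $\square$

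*Proof of 2(a).* For $H\le1$, average (2) over the field. For $H>1$, choose a constant $M$ such that the event
$$
|A_1|,|A_2|,|A_3|,|J_{xy}|\le M,\qquad h_y\ge3M
$$
has probability bounded below. On it, $\mu(\sigma_y=1)\ge1/2$ whatever $h_x$ is. Conditioning on $\sigma_y$ then gives
$$
1-\langle\sigma_x\sigma_y\rangle^2\ge\tfrac12\cosh^{-2}\beta(h_x+A_1+J_{xy}+A_3).
$$
Integrating over $h_x$, the left side of (1) is at least $c'T/H\ge c'T^{2/\alpha-\varepsilon}$. Apply Theorem 3 with $\varepsilon/2$. $\square$

*Proof of 1(b) and 2(b).* We follow the induction in [8, Proposition 5], with the Efron–Stein inequality [4] in place of the Poincaré inequality. Put
$$
I_{ij}=\tfrac12\big(\langle\sigma_j\mid\sigma_i=1\rangle-\langle\sigma_j\mid\sigma_i=-1\rangle\big).
$$
Then $I_{ii}=1$, and $I_{ij}$ does not depend on the field at $i$. Let $D_n$ be the supremum of $\sum_j\mathbb EI_{ij}^2$ over subsystems of at most $n$ sites, sites $i$, and deterministic shifts of the field.

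Let $m_j(J_i)$ be the magnetization at $j$ when $i$ is deleted and the row $J_i=(J_{ik})_k$ is added to the field. For $j\ne i$, $I_{ij}$ is the odd part of this function. Its second moment in $J_i$ is therefore at most the variance of $m_j(J_i)$.

Replacing $J_{ik}$ by an independent copy $J'_{ik}$ changes $m_j$ by $\delta_kI_{kj}$. Here $\delta_k$ is the change in $m_k$, and $I_{kj}$ refers to the smaller system, so it is independent of $h_k,J_{ik},J'_{ik}$. We have
$$
|\delta_k|\le\min(2,\beta|J_{ik}-J'_{ik}|),\qquad\int|\delta_k|\,dh_k=2|J_{ik}-J'_{ik}|.
$$
The Efron–Stein inequality gives $D_n\le1+\kappa D_{n-1}$ with $\kappa=\beta^2S$. In a Gaussian field with $T\le1$, integrating over $h_k$ first allows us to take instead
$$
\kappa=\frac CH\sup_i\sum_{k\ne i}\min\big(|i-k|^{-\alpha d/2},\ \beta|i-k|^{-\alpha d}\big)\le\frac{C'\beta^{\gamma}}H .
$$
Under either hypothesis $\kappa\le1/2$, so $D_n\le2$.

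The spin covariance matrix $\mathsf C$ satisfies $|\mathsf C_{ij}|\le|I_{ij}|$, whence $\mathbb E\|\mathsf C\|_{HS}^2\le2|\Lambda|$. The thermal variance of $R_\Lambda$ is $|\Lambda|^{-2}(\|\mathsf C\|_{HS}^2+2\langle\sigma\rangle\cdot\mathsf C\langle\sigma\rangle)$. Thus $V_L\le C|\Lambda|^{-1/2}$. $\square$

**Remark.** In [9] the critical field on the ring is defined by the total variance of $R_\Lambda$. That variance is at least $V_L$, and at most $5|\Lambda|^{-2}\mathbb E\|\mathsf C\|_{HS}^2$ by [8, Proposition 5]. Theorem 2 therefore holds for that definition too.

## 3 The couplings given the replicas

Fix the field. Write $\beta J_{xy}=a_{xy}g_{xy}$ with $g$ a standard Gaussian vector, and put $X(\sigma)=(a_{xy}\sigma_x\sigma_y)_{\{x,y\}}$. We write $\mu_g$ and $Z(g)$ to show the dependence on $g$.

Call a function $Y(\sigma)=c+v_Y\cdot X(\sigma)$ *quadratic*, and set
$$
\|Y\|=|v_Y|,\qquad G(Y)=g\cdot v_Y .
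$$
Replacing $g$ by $g+v_Y$ tilts $\mu$ by $e^Y$. Inside an $N$-box,
$$
a_{xy}\ge a:=\beta N^{-\alpha/2}.
$$
So if $Y=c+\sum c_{xy}\sigma_x\sigma_y$ involves only spins of that box, then $\|Y\|^2\le a^{-2}\sum c_{xy}^2$.

Given $\sigma^1,\dots,\sigma^k$, the density of $g$ is proportional to
$$
\exp\Big(-\tfrac12|g|^2+\sum_{l\le k}g\cdot X(\sigma^l)-k\log Z(g)\Big). \tag{3}
$$
Its negative logarithm has Hessian $I+k\operatorname{Cov}_\mu X$. As in the arguments of Pei and of Aronow and Lopatto used in [8], we combine this log-concavity with the Brascamp–Lieb inequality [2]. We need it in the following form.

**(BL)** *Let $e^{-U}$ be a smooth probability density with $\nabla^2U\succeq I$. If functions $\Phi,\kappa$ satisfy $(v\cdot\nabla\Phi)^2\le\kappa\,\nabla^2U(v,v)$ at every point and for every $v$, then $\operatorname{Var}\Phi\le\mathbb E\kappa$.*

**Lemma 5.** *(a) If $Y$ is quadratic and determined by $\sigma^1,\sigma^2$, and $\varphi$ is smooth, then*
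$$
\mathbb E_2\big[\varphi(\langle Y\rangle)G(Y)\big]=\mathbb E_2\Big[\varphi'(\langle Y\rangle)\operatorname{Var}_\mu Y+\varphi(\langle Y\rangle)\big(Y(\sigma^1)+Y(\sigma^2)-2\langle Y\rangle\big)\Big].
$$
*(b) If $Y$ is quadratic and determined by $\sigma^1$, then $\Delta(Y)=G(Y)-Y(\sigma^1)+\mathbb E_1\langle Y\rangle$ satisfies $\mathbb E_1e^{u\Delta(Y)}\le e^{u^2\|Y\|^2/2}$ for all real $u$.*

*(c) If $f$ is any function determined by $\sigma^1$, then $\operatorname{Var}_1f(\sigma^2)\le2\,\mathbb E_1\operatorname{Var}_\mu f$.*

Here $\langle Y\rangle$ and $\operatorname{Var}_\mu$ average only the argument of the function.

*Proof.* Integration by parts in (3) gives (a), and also $\mathbb E_1\Delta(Y)=0$. By (BL), $G(Y)$ has variance at most $\|Y\|^2$ under every exponential tilt of (3), which gives (b). For (c), note that
$$
(v\cdot\nabla\langle f\rangle)^2=\operatorname{Cov}_\mu(v\cdot X,f)^2\le\operatorname{Var}_\mu(v\cdot X)\operatorname{Var}_\mu f .
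$$
Hence $\operatorname{Var}_1\langle f\rangle\le\mathbb E_1\operatorname{Var}_\mu f$ by (BL). Add $\mathbb E_1\operatorname{Var}_\mu f$ to both sides. $\square$

Suppose that $n(\sigma,\sigma')$ is symmetric, quadratic in each argument, and zero on the diagonal. Write
$$
n^{kl}=n(\sigma^k,\sigma^l),\qquad\bar n(\sigma^1)=\mathbb E_1n^{12},\qquad\Delta^l=G(n(\sigma^l,\cdot))+\bar n(\sigma^l).
$$
Part (b) applies to $\Delta^1$, and by symmetry to $\Delta^2$. Part (a) with $\varphi=1$ gives a conditional form of the Ghirlanda–Guerra identity [10]:
$$
2\,\mathbb E_2n^{l3}=n^{12}+\bar n(\sigma^l)-\mathbb E_2\Delta^l,\qquad l=1,2. \tag{4}
$$

## 4 Proof of Theorem 4

For an $N$-box $B$, let $s_B(\sigma)=N^{-1/2}(\sigma_x)_{x\in B}$ and
$$
\Sigma_B=\mathbb E_1\big[s_B(\sigma^2)\otimes s_B(\sigma^2)\big].
$$
This matrix has trace one. Denote its eigenvalues by $\lambda_1(B)\ge\lambda_2(B)\ge\dots\ge0$, and put $\eta_N=(\beta^2N^{2-\alpha})^{-1/16}$.

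**Lemma 6.** *For every $N$-box $B$ and every $\eta\in[\eta_N,1/2]$,*
$$
\mathbb E\sum_j\lambda_j(B)\,\mathbf 1\{\eta^2\le\lambda_j(B)\le\eta\}\le C\sqrt\eta .
$$

We first deduce the theorem, in three steps:

1. The mass of the large eigenvalues hardly decreases when the box is doubled.
2. In $\Lambda^*$ there is at most one large eigenvalue.
3. The overlap in $B$ is governed by that eigenvalue.

We may assume that $N>1$ and $\eta_N\le1/2$. We let $L\to\infty$ along a sequence on which $V_L\to0$.

**Step 1.** We sum losses over dyadic scales, as in Dyson's argument [3]. Let $f_t(\lambda)=\lambda^2/(\lambda+t)$, which is convex in $\lambda$ and decreasing in $t$. Put $t_N=\eta_N^{3/2}$ and $\Psi_B=\operatorname{tr}f_{t_N}(\Sigma_B)$.

Let $B'$ be a $2^dN$-box. The diagonal blocks of $\Sigma_{B'}$ are the matrices $2^{-d}\Sigma_B$ of its children. Deleting the off-diagonal blocks does not increase the trace of a convex function, so
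$$
\Psi_{B'}\ge2^{-d}\sum_{B\subset B'}\operatorname{tr}f_{2^dt_N}(\Sigma_B).
$$
Moreover $f_t(\lambda)-f_{2^dt}(\lambda)\le2^d\lambda\min(\lambda/t,t/\lambda)$. For $t=t_N$ and $\lambda\notin[\eta_N^2,\eta_N]$, this is at most $2^d\lambda\sqrt{\eta_N}$. Lemma 6 covers the remaining eigenvalues. Since $\eta_N$ decreases geometrically from one scale to the next, a random $N$-box satisfies
$$
\mathbb E\Psi_B\le\mathbb E\Psi_{\Lambda^*}+C\sqrt{\eta_N}. \tag{5}
$$

**Step 2.** Let $\Gamma$ be the covariance of $s_{\Lambda^*}\otimes s_{\Lambda^*}$ under $\mu$. The squared Hilbert–Schmidt norm of the corresponding covariance for $\Lambda$ is at most the thermal variance of $R_\Lambda^2$. That variance is at most four times the thermal variance of $|R_\Lambda|$. As $|\Lambda|\le2^d|\Lambda^*|$, the operator norm satisfies $\mathbb E\|\Gamma\|\le C\sqrt{V_L}\to0$.

Write $\lambda_j^*=\lambda_j(\Lambda^*)$. Let $\xi,\xi'$ be the coordinates of $s_{\Lambda^*}(\sigma^2)$ along the first two eigenvectors of $\Sigma_{\Lambda^*}$. By Lemma 5(c), each of $\xi^2,\xi'^2,\xi\xi'$ has conditional variance at most $2\mathbb E_1\|\Gamma\|$. Since $\mathbb E_1\xi\xi'=0$,
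$$
(\lambda_2^*)^2\le\lambda_1^*\lambda_2^*=\operatorname{Var}_1(\xi\xi')-\operatorname{Cov}_1(\xi^2,\xi'^2)\le4\,\mathbb E_1\|\Gamma\| .
$$
Therefore
$$
\mathbb E\lambda_2^*\to0,\qquad\mathbb E|\xi^2-\lambda_1^*|\to0. \tag{6}
$$

Put $\eta_*=\eta_{|\Lambda^*|}$, which tends to zero, and fix $\eta\le1/2$. Eigenvalues below $\eta_*^2$ contribute at most $\sqrt{\eta_*}$ to $\Psi_{\Lambda^*}$. Those in $[\eta_*^2,\eta]$ contribute at most $C\sqrt\eta$ in expectation, by Lemma 6 applied at $\eta,\eta^2,\eta^4,\dots$ and finally at $\eta_*$. By (6), with probability tending to one at most one eigenvalue exceeds $\eta$. Hence
$$
\mathbb E\Psi_{\Lambda^*}\le\mathbb E\lambda_1^*+o(1). \tag{7}
$$

**Step 3.** Put $\zeta=\xi/\sqrt{\lambda_1^*}$ and $v_B=\mathbb E_1[\zeta s_B(\sigma^2)]$. The average of $|v_B|^2$ over all $N$-boxes equals $\lambda_1^*$. We have $\Sigma_B=v_B\otimes v_B+\Sigma_B^\perp$, where $\Sigma_B^\perp$ is the conditional second moment matrix of $s_B(\sigma^2)-\zeta v_B$. Take the trace over a plane containing $v_B$ and a top eigenvector of $\Sigma_B^\perp$. Using $f_t(\lambda)\ge\lambda-t$, we obtain
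$$
|v_B|^2+\|\Sigma_B^\perp\|\le\lambda_1(B)+\lambda_2(B)\le\Psi_B+2t_N .
$$
By (5) and (7), $\mathbb E\|\Sigma_B^\perp\|\le C\sqrt{\eta_N}+o(1)$.

Let $c_B=s_B(\sigma^1)\cdot v_B$. Then $\mathbb E_1(R_B-c_B\zeta)^2\le\|\Sigma_B^\perp\|$ and $c_B^2\le|v_B|^2\le1$. Consequently
$$
\mathbb E|R_B^2-c_B^2|\le2\big(\mathbb E\|\Sigma_B^\perp\|\big)^{1/2}+\mathbb E|\xi^2-\lambda_1^*|\le C\eta_N^{1/4}+o(1).
$$
Replacing $c_B^2$ by $\mathbb E_1R_B^2$ costs at most a factor $2$. $\square$

We now prove Lemma 6. We perturb the system by a Parisi recursion, as in [11]. The covariance bound (9) below is of the kind used in stochastic localization [6], and (10) is a version of the projected variance estimate in [8]. Lemma 5(b) carries the conclusion back to the unperturbed system.

*Proof of Lemma 6.* Fix the field and write $s=s_B$. The sum in the lemma is a function $\psi(\sigma^1)\in[0,1]$. Put
$$
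q=\lceil\eta^{-1/2}\rceil,\qquad r=q\lceil\eta^{-23/2}\rceil,\qquad\chi=r\eta^{-1/2},\qquad\theta_l=l/r .
$$

*The perturbed law.* For $y\in\mathbb R^B$, with $z$ standard Gaussian in $\mathbb R^B$, define
$$
F_r(g,y)=\log\big(Z(g)\langle e^{\chi\psi+y\cdot s}\rangle\big),\qquad F_{l-1}(g,y)=\theta_l^{-1}\log\mathbb E_ze^{\theta_lF_l(g,y+z)} .
$$
By Hölder's inequality, each $F_l$ is convex in $(g,y,\chi)$.

Define a law $Q$ as follows. The vector $g$ is standard Gaussian and $y_0=0$. Given $(g,y_1,\dots,y_{l-1})$, the increment $z_l=y_l-y_{l-1}$ has density $\exp\theta_l(F_l(g,y_l)-F_{l-1}(g,y_{l-1}))$ with respect to the standard Gaussian. Finally, $\sigma$ is drawn from $\mu_g$ tilted by $e^{\chi\psi+y_r\cdot s}$. Summation by parts shows that the density of $Q$, with respect to Gaussian and counting measure, is
$$
Z(g)\mu_g(\sigma)\exp\Big(\chi\psi(\sigma)+y_r\cdot s(\sigma)-\frac1r\sum_{l<r}F_l(g,y_l)\Big). \tag{8}
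$$

Jensen's inequality gives $F_l\ge\log Z+\chi\langle\psi\rangle+y\cdot\langle s\rangle$. Integrating out the $z_l$ in (8), we see that the law of $(g,\sigma)$ under $Q$ has density at most $e^{\chi+2r}$ with respect to the original law of $(g,\sigma^1)$.

When $\chi=0$ we have $F_0(g,0)\le\log Z+r/2$. Since $\partial_\chi F_0=\mathbb E_Q[\psi\mid g]$, convexity gives
$$
\mathbb E\psi\le\mathbb E_Q\psi+r/(2\chi)\le\mathbb E_Q\psi+\sqrt\eta .
$$
It is therefore enough to bound $\mathbb E_Q\psi$.

*Covariances.* Let $m_l$ and $C_l$ be the mean and covariance of $s(\sigma)$ given $(g,y_1,\dots,y_l)$. Write $\operatorname{Cov}_l$ for covariance under this conditioning. Differentiating the recursion gives $m_l=\nabla_yF_l$ and
$$
\nabla_y^2F_{l-1}=\mathbb E_Q[\nabla_y^2F_l\mid g,y_1,\dots,y_{l-1}]+\theta_l\operatorname{Cov}_{l-1}(m_l).
$$
By induction, $\theta_lC_{l-1}\preceq\nabla_y^2F_{l-1}\preceq C_{l-1}\preceq I$. Integration by parts in $z_l$ gives
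$$
\operatorname{Cov}_{l-1}(z_l,m_l)=\nabla_y^2F_{l-1},\qquad\operatorname{Cov}_{l-1}(z_l)=I+\theta_l\nabla_y^2F_{l-1}\preceq2I .
$$
By Cauchy–Schwarz, $\theta_l^2\|C_{l-1}\|^2\le2\operatorname{tr}\operatorname{Cov}_{l-1}(m_l)$. As $(m_l)$ is a martingale in the unit ball, $\sum_l\theta_l^2\mathbb E_Q\|C_{l-1}\|^2\le2$. Treating the indices with $\theta_l\le r^{-1/4}$ separately, we get
$$
\omega:=\frac1r\sum_{l<r}\mathbb E_Q\|C_l\|\le3r^{-1/4}. \tag{9}
$$

Split $\{0,\dots,r-1\}$ into $q$ equal intervals $\mathcal I_k$, and let $M_k$ be the average of $m_l$ over $\mathcal I_k$. Orthogonality of martingale increments gives
$$
\frac1r\sum_k\sum_{l\in\mathcal I_k}\mathbb E_Q|m_l-M_k|^2\le\frac1q .
$$
By (8), given $\sigma$, the negative log-density of $(g,z_1,\dots,z_r)$ has Hessian $I+r^{-1}\sum_{l<r}\nabla^2F_l$. Let $v$ be a direction in these variables, let $v_l$ be the induced direction of $(g,y_l)$, and let $e$ be a unit direction in $y$. Then
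$$
v\cdot\nabla(e\cdot M_k)=\frac qr\sum_{l\in\mathcal I_k}\nabla^2F_l(v_l,e).
$$
Cauchy–Schwarz for the nonnegative forms $\nabla^2F_l$, followed by (BL), yields
$$
\operatorname{Var}_Q(e\cdot M_k\mid\sigma)\le\frac{q^2}r\sum_{l\in\mathcal I_k}\mathbb E_Q\big[\|C_l\|\,\big|\,\sigma\big]. \tag{10}
$$

*Comparison.* Evaluate $\Sigma_B$ at $\sigma^1=\sigma$. Its eigenvectors with eigenvalues in $[\eta^2,\eta]$ span a space of dimension at most $\eta^{-2}$. Let $P=P(\sigma)$ be the orthogonal projection onto the part of this space orthogonal to the $q$ vectors $\mathbb E_Q[M_k\mid\sigma]$. Then
$$
\psi(\sigma)\le\operatorname{tr}(P\Sigma_B)+q\eta .
$$
By (10), $q^{-1}\sum_k\mathbb E_Q|PM_k|^2\le\eta^{-2}q\omega$.

The function $Y=|Ps|^2$ is quadratic and determined by $\sigma$, and
$$
\|Y\|^2\le\frac{2\operatorname{tr}P}{a^2N^2}\le2\eta^{14}.
$$
Under the original law, $\mathbb E_1\langle Y\rangle=\operatorname{tr}(P\Sigma_B)$. Integration by parts in $g$ under (8), with $\sigma$ fixed, therefore gives
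$$
\operatorname{tr}(P\Sigma_B)=\frac1r\sum_{l<r}\mathbb E_Q\big[|Pm_l|^2+\operatorname{tr}(PC_l)\,\big|\,\sigma\big]+\mathbb E_Q[\Delta(Y)\mid\sigma],
$$
where $\Delta(Y)$ is the function of $(g,\sigma)$ defined in Lemma 5(b).

That lemma and the density bound give $\mathbb E_Qe^{u\Delta(Y)}\le\exp(\chi+2r+u^2\eta^{14})$. Hence $\mathbb E_Q\Delta(Y)\le2\eta^7\sqrt{\chi+2r}$. Altogether,
$$
\mathbb E_Q\psi\le q\eta+\frac1q+\eta^{-2}(q+1)\omega+2\eta^7\sqrt{\chi+2r}.
$$
By (9) and the choice of $q,r,\chi$, each term is at most $C\sqrt\eta$. $\square$

## 5 Proof of Theorem 3

We may take $\varepsilon<1$. Suppose the theorem is false. Then there are a sequence $\beta\to\infty$ and corresponding fields such that (1) holds and $\liminf_LV_L=0$. In this section, limits are taken along this sequence or a subsequence, and constants may depend on $\varepsilon$.

Choose powers $N_1$ and $\varrho$ of $2^d$ with $N_1\asymp\beta^{2/\alpha-\varepsilon/2}$ and $\varrho\asymp\beta^{\varepsilon/8}$. Put $N_0=1$ and $N_k=N_1\varrho^{k-1}$ for $k\ge1$. There is a constant $k_*$ such that $(\beta^2N_{k_*}^{2-\alpha})^{-1/64}\le\beta^{-3}$. By Theorem 4 we can choose $L=L(\beta)$ so that (1) holds and a random $N_{k_*}$-box satisfies
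$$
\mathbb E|R_B^2-\mathbb E_1R_B^2|\le C\beta^{-3}. \tag{11}
$$

For a random $N_k$-box let $p_k=\frac12\mathbb E(1-R_B^2)$. By Jensen's inequality,
$$
0=p_0\le p_1\le\dots\le p_{k_*}=:p .
$$
Partition an $N$-box into pairs of neighbours. The number of pairs on which $\sigma^1\sigma^2$ is not constant is at most $N(1-|R_B|)/2$. So (1) gives $p\ge\frac14\beta^{-2/\alpha+\varepsilon}$.

At *level* $k\ge1$, $B$ is a random box with $N=N_k$ sites, and its $N_{k-1}$-boxes $A$ are called *tiles*. Recall that $a=\beta N^{-\alpha/2}$. The choice of scales gives
$$
a^2p^2N|A|\ge c\beta^{\varepsilon}\ \ (k\ge2),\qquad a^2pN\ge c\beta^{\varepsilon}\ \ (k=1),\qquad a|A|\ge c\beta^{\varepsilon/4}\ \ (k\ge1). \tag{12}
$$
Indeed, $\beta^2N_1^{-\alpha}\ge c\beta^{\varepsilon/2}$ and $pN_1\ge c\beta^{\varepsilon/2}$, and the first expression equals $\beta^2N_1^{-\alpha}(pN_1)^2\varrho^{(2-\alpha)(k-1)-1}$.

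For $W\subset B$ define
$$
n_W(\sigma,\sigma')=\frac1N\,\#\{(x,y)\in W\times B:\ \sigma_x\sigma_y\ne\sigma'_x\sigma'_y\}.
$$
This is a pseudometric, additive in $W$ and quadratic in each argument, with $\|n_W(\sigma,\cdot)\|\le1/a$. We use the notation $n_W^{kl}$, $\bar n_W$ and $\Delta^l_W$ of (4), and abbreviate
$$
\ell_W^{kl}=\bar n_W(\sigma^k)+\bar n_W(\sigma^l).
$$
Note that $n_A^{12}=|A|(1-R_AR_B)/2$ and $\mathbb En_B^{12}\le pN$.

We call level $k$ *tame* if for every $\delta>0$ there are a constant $C$ and functions $z(\sigma)\ge0$, which may depend on $\beta$, the field and the box, such that for large $\beta$
$$
\mathbb Ez(\sigma^1)\le CpN,\qquad\mathbb E\big[n_B^{12};\ n_B^{12}>z(\sigma^1)+z(\sigma^2)\big]\le\delta pN .
$$
By (11), level $k_*$ is tame, with $z=2\bar n_B$.

Given $K,b>0$, call a tile *heavy* for $(\sigma^1,\sigma^2)$ if $n_A^{12}>K\ell_A^{12}+b$.

**Lemma 7.** *Suppose that level $k$ is tame and that $b=b(\beta)$ satisfies $a^2bpN\ge c\beta^\varepsilon$. If $W$ is the union of the heavy tiles, then*
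$$
\lim_{K\to\infty}\limsup_{\beta\to\infty}\frac{\mathbb En_W^{12}}{pN}=0 .
$$

*Proof of Theorem 3 (given Lemma 7).* We first show that all levels are tame. Let level $k\ge2$ be tame, and take $b=p|A|$, which (12) allows. We have $|A|(1-R_A^2)/2\le2n_A^{12}$. If the left side exceeds $z(\sigma^1)+z(\sigma^2)$ with $z=2K\bar n_A+b$, then $A$ is heavy. Lemma 7 now shows that level $k-1$ is tame.

Pass to a subsequence on which every $p_k/p$ converges, and let $k\ge1$ be the first index with a positive limit. Thus $p_{k-1}=o(p)$. We obtain contradictory bounds on $\mathbb E(\bar n_A(\sigma^1)/|A|)^2$ for a random tile at level $k$.

Let $\phi$ be the fraction of tiles with $R_AR_B\le0$. Then $|R_B|$ is at least the average of $|R_A|$ minus $2\phi$. This gives $2p_k\le4p_{k-1}+4\mathbb E\phi$, so $\mathbb E\phi\ge cp$. Each such tile has $n_A^{12}\ge|A|/2$. Apply Lemma 7 with $b=|A|/4$ and a large fixed $K$. With probability at least $cp/2$, a random tile is of this kind and is not heavy, and then $\ell_A^{12}\ge|A|/(4K)$. Hence
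$$
\mathbb E\big(\bar n_A(\sigma^1)/|A|\big)^2\ge c'p . \tag{13}
$$

Next let $A,A'$ be independent random tiles of $B$. Let $n(\sigma,\sigma')$ be the fraction of pairs $(x,y)\in A\times A'$ with $\sigma_x\sigma_y\ne\sigma'_x\sigma'_y$. Then $n^{12}=(1-R_AR_{A'})/2$ and $\|n(\sigma,\cdot)\|\le1/(a|A|)$. Also $n^{12}+n^{13}+n^{23}\le2$, so (4) gives
$$
\bar n(\sigma^1)+\bar n(\sigma^2)\le4(1-n^{12})+\mathbb E_2(\Delta^1+\Delta^2).
$$
Multiply by $n^{12}$ and take expectations:
$$
\mathbb E\bar n(\sigma^1)^2\le2\,\mathbb E\big[n^{12}(1-n^{12})\big]+\mathbb E\big[n^{12}|\Delta^1|\big].
$$
The first term equals $\frac12\mathbb E(1-R_A^2R_{A'}^2)\le2p_{k-1}$. By Lemma 5(b) and (12), the second is at most $p\log\beta/(a|A|)+o(p)=o(p)$. Since $\bar n_A/|A|$ is the average of $\bar n$ over $A'$, this contradicts (13). $\square$

For Lemma 7 we need to know that, on the heavy tiles of two replicas, a third replica is close to one of them. The use of three replicas, and of shifts of the couplings that depend on the configuration, is taken from [9, Section 5.2].

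**Lemma 8.** *Let $e_j=\sqrt j\,(\log\beta)/a$. There is a set of good pairs $(\sigma^1,\sigma^2)$, depending on the field and the box, whose complement has probability $O(\beta^{-D})$ for every $D$. For a good pair and every union $W$ of $j$ tiles,*

*(i) $\mathbb E_2|\Delta_W^l|\le e_j$ for $l=1,2$;*

*(ii) $|\bar n_W(\sigma^1)-\bar n_W(\sigma^2)|\le2n_W^{12}+2e_j$;*

*(iii) $\mathbb E_2\min(n_W^{13},n_W^{23})\le4(\ell_W^{12}+2e_j)$.*

*Proof of Lemma 7 (given Lemma 8).* Write $m=n_W^{12}$. If the lemma fails, then $\mathbb Em\ge cpN$ along a subsequence, for some $K=K(\beta)\to\infty$. Since $m$ decreases in $K$, we may assume $K\le\log\beta$. We show that the replicas which make a heavy pair with $\sigma^1$ essentially form one class, and then that the weight of this class is too often small for that to be possible.

**Step 1.** Take $z$ from the definition of tameness with $\delta=c/4$, add $pN$ to it, and write $z=z(\sigma^1)$. By symmetry, $\mathbb E[m;\,n_B^{12}\le2z]\ge3cpN/8$. For a large constant $C_0$, the event
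$$
\mathcal H_{12}=\{(\sigma^1,\sigma^2)\text{ is good},\ \ z/C_0\le m\le2z\}
$$
therefore satisfies
$$
\mathbb E[z;\mathcal H_{12}]\ge cpN/10,\qquad\text{while}\qquad\mathbb Ez\le CpN. \tag{14}
$$
The number of heavy tiles is $j\le m/b$, and on $\mathcal H_{12}$ we have $m\ge pN/C_0$. By the assumption on $b$ and by (iii), on $\mathcal H_{12}$ and for large $\beta$,
$$
\ell_W^{12}\le m/K,\qquad e_j\le m/K,\qquad\mathbb E_2\min(n_W^{13},n_W^{23})\le12m/K. \tag{15}
$$

**Step 2.** Define $W'$ and $\mathcal H_{13}$ in the same way from $(\sigma^1,\sigma^3)$. We claim that
$$
\mathbb E\big[z;\ \mathcal H_{12},\ \mathcal H_{13},\ n_W^{13}<m/2\big]=o(pN). \tag{16}
$$
Put $\kappa=K^{-1/2}$. By (15) and Markov's inequality, at a cost $o(pN)$ we may also assume
$$
\min(n_W^{13},n_W^{23})\le\kappa z,\qquad\min(n_{W'}^{12},n_{W'}^{23})\le\kappa z .
$$
We may assume that $(\sigma^2,\sigma^3)$ is good as well, because $z\le C_0N\le\beta^C$ on $\mathcal H_{12}$.

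The triangle inequality gives $n_W^{23}>m/2$, so $n_W^{13}\le\kappa z$. Set $(i,i',l)=(3,2,1)$ if $n_{W'}^{12}\le\kappa z$, and $(i,i',l)=(1,2,3)$ otherwise. In both cases
$$
n_W^{li}\le\kappa z,\qquad n_{W'}^{li'}\le\kappa z,\qquad n_W^{ii'},\,n_{W'}^{ii'}\ge z/C_0-\kappa z. \tag{17}
$$
On each of $W$ and $W'$, every replica either belongs to the pair defining that set or is within $\kappa z$ of a member of that pair. By (15) and (ii), $\bar n_W$ and $\bar n_{W'}$ are at most $C\kappa z$ at all three replicas.

Let $W^+$ be the union of the tiles with
$$
n_A^{ii'}>K^{1/4}\ell_A^{ii'}+K^{-1/4}b .
$$
Each of $W,W'$ has at most $2z/b$ tiles. Hence $W\setminus W^+$ and $W'\setminus W^+$ contribute at most $CK^{-1/4}z$ to $n^{ii'}$. By (17) and the triangle inequality, applied on $W\cap W^+$ and on $W'\cap W^+$,
$$
\min\big(n_{W^+}^{li},n_{W^+}^{li'}\big)\ge z/(2C_0).
$$

For either fixed choice of $(i,i',l)$, the set $W^+$ is determined by $(\sigma^i,\sigma^{i'})$. It has at most $K^{1/4}n_B^{ii'}/b$ tiles, and $\ell_{W^+}^{ii'}\le K^{-1/4}n_B^{ii'}$. By (iii) and Jensen's inequality, the expectation of the last minimum over good pairs is at most
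$$
4K^{-1/4}pN+\frac{8K^{1/8}\log\beta}a\sqrt{\frac{pN}b}=o(pN).
$$
This proves (16).

**Step 3.** On $\mathcal H_{12}$ put $Y=n_W(\sigma^1,\cdot)/m$ and $u=\langle Y\rangle$. Fix $t>0$ and let
$$
\varphi(u)=\int_t^\infty\frac{dv}{v(v+1)(v+u)} .
$$
On $[0,\infty)$ both $\varphi$ and $\varphi'$ are bounded, $\varphi'\le0$, and
$$
\big(u(1-u)\varphi(u)\big)'=\frac1{u+t}-\log(1+1/t).
$$
By (i) and (15), $\mathbb E_2|G(Y)|\le2/K$. The triangle inequality gives
$$
\operatorname{Var}_\mu Y=u(1-u)-\langle Y(1-Y)\rangle\ge u(1-u)-\frac1m\big\langle\min\big(n_W(\sigma^1,\cdot),n_W(\sigma^2,\cdot)\big)\big\rangle .
$$
Insert these bounds in Lemma 5(a), using $Y(\sigma^1)+Y(\sigma^2)=1$ and (15). On $\mathcal H_{12}$ we obtain
$$
\mathbb E_2\frac1{u+t}\ge\log(1+1/t)-\frac{C_t}K . \tag{18}
$$

Let $\pi$ be the Gibbs measure of the set of $\sigma^3$ for which $\mathcal H_{13}$ holds. Let $\pi'$ be the measure of those which in addition have $Y(\sigma^3)<1/2$. Then $u\ge(\pi-\pi')/2$. Considering separately the cases $\pi'\le\pi/2$, $\pi\le t$, and neither, we find
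$$
\frac1{u+t}\le\frac4\pi+\frac{2\pi'}{t^2}.
$$
Averaging over $\sigma^2$ gives $\mathbb E[z/\pi;\mathcal H_{12}]\le\mathbb Ez$, and (16) says that $\mathbb E[z\pi';\mathcal H_{12}]=o(pN)$. Together with (14) and (18), this yields $\frac c{10}\log(1+1/t)\le4C$. For small $t$ this is false. $\square$

*Proof of Lemma 8.* Fix $W$ and write $m=n_W^{12}$. Let $No_l$ be the number of pairs $(x,y)\in W\times B$ at which $\sigma^l_x\sigma^l_y$ differs from the value common to the other two replicas. Then
$$
m=o_1+o_2,\qquad n_W^{13}=o_1+o_3,\qquad n_W^{23}=o_2+o_3 .
$$
Let $Nw_x$ be the number of pairs counted in $n_W^{12}$ that have $x$ as a coordinate. Thus $w_x\le\mathbf 1_W(x)+|W|/N\le2$ and $\sum_xw_x=2m$. Define
$$
f_1(\sigma)=\tfrac12\sum_xw_x\sigma^2_x\sigma_x,\qquad f_2(\sigma)=\tfrac12\sum_xw_x\sigma^1_x\sigma_x .
$$
Summing pair by pair shows that $f_1(\sigma^1)=0$, $f_1(\sigma^2)=m$ and $|f_1(\sigma^3)|\le o_1$. The symmetric statements hold for $f_2$. Since $\sum w_x^2\le4m$, we have $\|f_1^2\|\le\sqrt2\,m/a$.

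For any $\sigma$, put $\tau=\sigma^2\sigma$ and $n_x=n_{\{x\}}(\sigma^2,\sigma)$. Then $\mathbf 1\{\tau_x\ne\tau_y\}\le n_x+n_y$, and the average of $n_y$ over $B$ is at most $2n_x$ for each $x$. Hence
$$
m^2-f_1(\sigma)^2=\tfrac12\sum_{x,y}w_xw_y\mathbf 1\{\tau_x\ne\tau_y\}\le2m\sum_xw_xn_x\le6m\,n_W(\sigma^2,\sigma).
$$

Let $Y=f_1^2/(6m)$, with $Y=0$ if $m=0$, and let $Y'=n_W(\sigma^2,\cdot)$. We have shown that $\|Y\|\le1/a$, that $Y$ is minimal at $\sigma^1$, and that $Y-Y(\sigma^2)\ge-Y'$. For every $g$ and $u\ge0$ it follows that
$$
\mu_{g+uv_Y}(\sigma^1)\le\mu_g(\sigma^1),\qquad\mu_{g+uv_Y}(\sigma^2)\le\mu_{g-uv_{Y'}}(\sigma^2).
$$
The last bound does not depend on $\sigma^1$.

Put $\Xi^1_W=G(Y)-\bar n_W(\sigma^2)$. With the field and the box fixed, two Gaussian changes of variable give
$$
\begin{aligned}
\mathbb Ee^{u\Xi^1_W}&=\sum_{\sigma^1,\sigma^2}e^{u^2\|Y\|^2/2-u\bar n_W(\sigma^2)}\,\mathbb E\big[\mu_{g+uv_Y}(\sigma^1)\mu_{g+uv_Y}(\sigma^2)\big]\\
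&\le e^{u^2/(2a^2)}\sum_{\sigma^2}e^{-u\bar n_W(\sigma^2)}\,\mathbb E\mu_{g-uv_{Y'}}(\sigma^2)\\
&=e^{u^2/(2a^2)}\,\mathbb Ee^{-u\Delta_W^2-u^2\|Y'\|^2/2}\ \le\ e^{u^2/(2a^2)},
\end{aligned}
$$
where the last step is Lemma 5(b). Define $\Xi^2_W$ by exchanging the two replicas. The same exponential bound holds for $\Xi^2_W$ and for $\pm\Delta^l_W$.

Let $\Theta$ be the maximum of $a/\sqrt j$ times these six variables, over all $j\ge1$ and all unions $W$ of $j$ tiles. Then
$$
\mathbb P(\Theta>v)\le\sum_{j\ge1}6N^je^{-jv^2/2}.
$$
As $N\le\beta^C$, we get $\mathbb E(\Theta-\frac12\log\beta)_+=O(\beta^{-D})$ for every $D$. Call the pair good if $\mathbb E_2\Theta\le\log\beta$. Markov's inequality gives the stated probability, and (i) holds by definition. Subtracting the two identities (4) gives (ii).

Adding them gives $4\mathbb E_2o_3\le\ell_W^{12}+2e_j$. If $m>0$, Lemma 5(a) with $\varphi=1$, applied to $f_1^2$ and $f_2^2$, gives
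$$
4\,\mathbb E_2[o_1o_2]\le2\,\mathbb E_2\langle m^2-f_1^2-f_2^2\rangle=\mathbb E_2\big[G(f_1^2)+G(f_2^2)\big]\le6m(\ell_W^{12}+2e_j).
$$
Since $\min(n_W^{13},n_W^{23})\le o_3+2o_1o_2/m$, this proves (iii). If $m=0$, the minimum equals $o_3$. $\square$

## 6 Possible generalizations

1. *Additional interactions.* Sections 3–5 use only that the field term is independent of the Gaussian couplings. Theorems 3 and 4 therefore hold with any further independent term in the Hamiltonian, such as a ferromagnetic interaction.

2. *The size of the fluctuations.* Our argument gives no explicit lower bound on $\liminf_LV_L$. For $d=1$ and a Gaussian field of bounded strength, it is of order $T$ [9]. Is the same true in a uniform field?

3. *Finer asymptotics.* Theorem 2 leaves a factor $T^{-o(1)}$ undetermined. For a uniform field, we have not proved an upper bound on the critical field to match Theorem 1(a).

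4. *Other couplings.* Gaussian shifts and log-concavity are used throughout. The proofs do not cover $\pm1$ or diluted couplings.
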